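\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\fE}{\mathfrak E}
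\newcommand{\fF}{\mathfrak F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sM}{\mathsf M}
\newcommand{\hG}{\widehat G}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\scn}{\mathrm{sc}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Hs}{\mathrm{Hs}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\inv}{inv}

\begin{document}

\title[Level lowering over function fields]{Level lowering for split semisimple groups\\ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ribet's theorem removes a prime from the level of a modular form whose mod $\ell$ Galois representation is irreducible and unramified at that prime. We prove its analogue for every split semisimple group over a global function field and every $\ell$ different from the characteristic. The residual Langlands parameter is only required to be irreducible with trivial centralizer in the adjoint group. There is no congruence condition on the place, no Taylor--Wiles hypothesis, and no hypothesis on torsion in cohomology.
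\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The level part of Serre's conjecture \cite{Ser87} predicts that a modular mod $\ell$ Galois representation already occurs at a level involving only the primes where it ramifies. Its central case is the following theorem of Mazur and Ribet.

\begin{theorem}[\cite{Rib90,Rib91}]
Let $\ell$ be an odd prime and $f$ a newform of weight $2$ on $\Gamma_0(Np)$, where $p\nmid N\ell$ is prime. If $\bar\rho_{f,\ell}$ is irreducible and unramified at $p$, then it arises from a newform of weight $2$ and level dividing $N$.
\end{theorem}

Mazur showed that a counterexample would have scalar Frobenius at $p$, which settles the case $p\not\equiv1\bmod\ell$. Ribet treated the remaining case by passing through a quaternion algebra. Both arguments were carried over to Hilbert modular forms \cite{Jar99,Raj01}.

In higher rank there are two kinds of results. The first extend Mazur's principle to particular groups, under conditions on the prime: see Helm \cite{Hel06} and Boyer \cite{Boy19} for unitary groups at split primes, and van Hoften \cite{vH21} and Wang \cite{Wan22} for $\mathrm{GSp}_4$. Our starting point is the theorem of Fu \cite{Fu22} for $\mathrm{GU}(1,2)$ at an inert prime $p$, which assumes $\ell\nmid(p-1)(p^3+1)$ and a vanishing hypothesis for cohomology. Results of the second kind come from automorphy lifting theorems and need Taylor--Wiles hypotheses on the residual image \cite{BLGGT,EGPZ}. Over function fields, this method was applied to $\mathrm{GL}_n$ by B\"ockle and Khare \cite{BK05}, and \cite{BHKT} proves a lifting theorem for split semisimple groups at everywhere unramified parameters with large image. Salmon \cite{Sal21} proved an implication in the opposite direction in characteristic zero: a parahoric fixed vector bounds the monodromy.

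In this article we prove the full analogue of Ribet's theorem for all split semisimple groups over function fields. Let $F$ be a global function field of characteristic $p$, let $G$ be a split semisimple group, and let $k=\overline\F_\ell$ with $\ell\ne p$. V.~Lafforgue \cite{Laf18} decomposes the $\Ql$-valued cusp forms on $G(\A)$ according to Langlands parameters. By a \emph{cuspidal representation} $\pi$ we mean an irreducible subrepresentation of one summand. We write $\sigma_\pi$ for its parameter and $\bar\sigma_\pi:\Gal(F^s/F)\to\hG(k)$ for the semisimplified reduction \cite[\S4]{BHKT}.

We call $\sigma:\Gal(F^s/F)\to\hG(k)$ \emph{stable} if its image lies in no proper parabolic subgroup and its centralizer in $\hG^\ad$ is the trivial group scheme. For $\hG=\mathrm{SL}_n$ this means that $\sigma$ is irreducible. In general it holds if $\sigma$ acts irreducibly on a representation $V$ for which $\hG^\ad\to\mathrm{PGL}(V)$ is a closed immersion. A level $K$ is \emph{$\ell$-free} if the finite groups $G(F)\cap gKg^{-1}$ have order prime to $\ell$, for instance if one factor of $K$ is pro-$p$.

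\begin{theorem}[see Section \ref{ss:main}]\label{thm:main}
Let $\pi$ be a cuspidal representation of $G(\A)$, let $v$ be a place of $F$, and let $K=K^vG(O_v)$ be an $\ell$-free level. Suppose that
\begin{enumerate}
\item $\pi^{K^v}\neq0$;
\item $\pi_v$ has a nonzero Iwahori-fixed vector, or more generally is $\ell$-unipotent (Definition \ref{def:unip});
\item $\bar\sigma_\pi$ is stable;
\item $\bar\sigma_\pi$ is unramified at $v$.
\end{enumerate}
Then there is a cuspidal representation $\tilde\pi$ with $\tilde\pi^K\ne0$ and $\bar\sigma_{\tilde\pi}\cong\bar\sigma_\pi$.
\end{theorem}

The theorem includes the exceptional groups, the prime $\ell=2$, and the case where $q_v\equiv1\bmod\ell$ and Frobenius at $v$ is central. The $\ell$-free condition serves only to pass to characteristic zero; Theorem \ref{thm:modl} is a mod $\ell$ statement without it.

Hypothesis (2) is automatic if the local correspondence of Genestier and Lafforgue \cite{GL17} has the following expected property.
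\begin{enumerate}[label=(LI)]
\item An irreducible smooth representation of $G(F_v)$ whose parameter maps inertia to an $\ell$-group is $\ell$-unipotent.
\end{enumerate}
When $p$ does not divide the order of the Weyl group, (LI) follows from the computation of inertial parameters by Cotner and Feng \cite{CF26}, together with \cite{Fin21,LH23}. We use it only in the next statement, where we keep it as a hypothesis.

\begin{corollary}\label{cor:all}
Let $\pi$ be a cuspidal representation with $\pi^K\neq0$ and $\bar\sigma_\pi$ stable. Let $\Sigma$ be a finite set of places at which $\bar\sigma_\pi$ is unramified and {\rm(LI)} holds. If $K'=K^\Sigma\prod_{v\in\Sigma}G(O_v)$ is $\ell$-free, then $\bar\sigma_\pi$ arises from a cuspidal representation of level $K'$.
\end{corollary}

We do not examine the eigenvalues of Frobenius. Instead we attach a cohomology group $h(A)$ to each object $A$ of the Iwahori--Hecke category at $v$, using shtukas with one leg fixed at $v$. The unit object gives the automorphic forms of Iwahori level. Suppose that the level cannot be lowered. After localization at $\bar\sigma_\pi$, the functor $h$ then kills the two-sided ideal generated by the constant sheaf $C$ on $G/B$.

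The main new ingredient, Theorem \ref{thm:local}, shows that this is impossible. Twisting by Wakimoto sheaves on both sides gives every object a support in $\cB\times\cB$, where $\cB$ is the flag variety of $\hG$. Since the parameter is unramified, a rank one computation shows that the union of these supports contains each line in the first factor that it meets. It therefore contains a pair of flags in general position. But if $C$ is killed, all supports are covered by Bott--Samelson varieties of too small a dimension.

Theorem \ref{thm:local} is what the equivalences of Bezrukavnikov \cite{Bez16} and Bezrukavnikov--Riche \cite{BR24} suggest. Our proof uses neither, and so works for all $\ell$; it builds on the constructions of Gaitsgory \cite{Gai01} and Arkhipov--Bezrukavnikov \cite{AB09}. The global arguments adapt those of Xue \cite{Xue20b}, Salmon \cite{Sal21} and Eteve--Xue \cite{EX24} to a fixed leg, and use the formalism of Drinfeld and Lafforgue--Zhu \cite{LZ18}. The idea of viewing cohomology as a trace on the Hecke category is taken from Zhu \cite{Zhu25}; Yang \cite{Yan25} applied it to Ihara's lemma.

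We do not obtain the corresponding theorem over number fields. Our argument needs legs for all representations of $\hG$, and Shimura varieties supply only finitely many.

Section \ref{sec:shtukas} constructs the functor $h$. Section \ref{sec:local} proves the local theorem, and Section \ref{sec:lowering} deduces the results above.

\subsection{Notation and conventions}
\begin{itemize}
\item $X$ is the smooth projective geometrically connected curve over $\F_q$ with function field $F$, and $\F\subset F^s$ is the algebraic closure of $\F_q$. We put $\bar\eta=\Spec F^s$. The Weil group of $F$ is $\Gamma$.
\item A level is a compact open subgroup $K=\prod_uK_u$ with $K_u\subset G(O_u)$.
\item The dual group $\hG$ is taken over $k$. Its simply connected cover and adjoint quotient are $\hG^\scn$ and $\hG^\ad$.
\item Stacks of shtukas are considered on perfect $\F$-schemes, and their bases are products over $\F$. Sheaves have coefficients in $k$, and Tate twists are omitted.
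\item Cohomological functors are $k$-linear and take values in graded objects.
\end{itemize}

\section{Shtukas, fixed legs and excursion operators}\label{sec:shtukas}

\subsection{Hecke categories and central sheaves}
Fix a place $v$ and a point $\bar v\in X(\F)$ above it. Let $\Iw\subset\Hs$ be the standard Iwahori and hyperspecial subgroups of the loop group $LG^\ad$ at $\bar v$. For $P\in\{\Iw,\Hs\}$ put $\cD_P=D^b_c(P\backslash LG^\ad/P)$. We write convolution as juxtaposition and denote the unit by $\delta$. An object is \emph{neutral} if it is supported on the neutral component. The neutral components of the affine flag varieties of $G$ and $G^\ad$ are universally homeomorphic. Let $C\in\cD_\Iw$ be the constant sheaf on $\Hs/\Iw$.

Let $\bar S$ be the spectrum of a valuation ring of $F^s$ above $\bar v$. For $W\in\Rep(\hG^\scn)$, the Satake sheaf $\cS_W$ lives on the generic fiber of the local Hecke stack of type $P$ over $\bar S$. Let $\bar\cS_W$ be its derived direct image to the whole stack, and let $Z_W\in\cD_P$ be the special fiber of $\bar\cS_W$. For $P=\Hs$ this is the Satake sheaf, and for $P=\Iw$ it is Gaitsgory's central sheaf. The K\"unneth formula gives $\bar\cS_V*\bar\cS_W\cong\bar\cS_{V\otimes W}$, which makes $Z$ monoidal \cite{Gai01,AR}. The object $Z_W$ is neutral when $W\in\Rep(\hG^\ad)$.

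Fix an element $\tau$ of the inertia group at $\bar v$ that generates its pro-$\ell$ quotient. It acts on $Z_W$ by the monodromy automorphism $m_W$.

\subsection{Moduli problems}
Fix a level $K^v$ away from $v$, containing the principal congruence subgroup of a divisor $N$ prime to $v$. Put $U=(X\smallsetminus(N\cup v))_\F$. For a perfect $\F$-scheme $S$, let $\Fr=\id_X\times\Frob_S$.

Let $I$ be a finite set. Consider points $(y_i)\in U^I(S)$ and a $G$-bundle $\cV$ on $(X\smallsetminus v)\times_{\F_q} S$, with an isomorphism $\cV\cong\Fr^*\cV$ away from the $y_i$ and a compatible $K^v$-level structure. A \emph{$P$-lattice} in $\cV$ is an extension of $\cV$ to the formal disc at $\bar v$ as a torsor under the parahoric model of $G$ of type $P$. On the punctured disc we have $\cV\cong(\Fr^{\deg v})^*\cV$, so pullback defines a bijection $\varphi$ of the set of lattices. Two lattices of types $P$ and $P'$ have a relative position $\inv(\cE,\cE')\in P\backslash LG^\ad/P'$.

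\begin{definition}
The stack $\Sht^P_I$ classifies the data $((y_i),\cV)$ together with a $P$-lattice $\cE$ such that $\inv(\cE,\varphi\cE)$ lies in the neutral component.
\end{definition}

Gluing $\cE$ and its Frobenius translates to $\cV$ identifies $\Sht^P_I$ with the usual stack of shtukas of level $K^vP$, with legs $y_i$ and one more leg at $\bar v$. Its bounded parts are perfections of finite-dimensional Deligne--Mumford stacks locally of finite type. Let $\mathrm{pr}$ be the projection to $U^I$. For $W\in\Rep(\hG^I)$ and neutral $A\in\cD_P$, put
\[
\cH_I(W,A)=\bigoplus_jR^j\mathrm{pr}_!\bigl(\cS_W\otimes\inv(\cE,\varphi\cE)^*A\bigr),\qquad h_P(A)=\cH_\emptyset(k,A).
\]
Here $\cS_W$ is the Satake sheaf at the legs $y_i$, and direct images are colimits over quasi-compact open substacks. The graded vector space $h_P(A)$ vanishes in large degrees. These sheaves have the following standard structures \cite[\S\S1--4]{Laf18}, \cite[\S\S1,7]{Xue20a}.
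\begin{enumerate}[label=(H\arabic*)]
\item Triangles in $A$ and short exact sequences in $W$ give long exact sequences.
\item For a map $\zeta:I\to I'$, the pullback of $\cH_I(W,A)$ to $U^{I'}$ is $\cH_{I'}(W|_{\hG^{I'}},A)$. We call this fusion.
\item There are commuting partial Frobenius isomorphisms $F_i:\Frob_i^*\cH_I(W,A)\cong\cH_I(W,A)$. Under fusion, $F_{i'}$ is the product of the $F_i$ with $\zeta(i)=i'$.
\end{enumerate}
The fixed leg plays no role in (H2) and (H3). Their constructions only factor and rotate the modifications of $\cV$ at the $y_i$, and this changes neither the lattices at $\bar v$ nor the map $\varphi$.

\subsection{Excursion operators}
For a group $\Theta$, let $\fF_\Theta$ be the ring of regular functions of variables $g_\gamma\in\hG$ indexed by $\gamma\in\Theta$. The group $\hG$ acts on it by conjugation. Let $\cC_\Theta$ be the category with the objects of $\Rep(\hG)$ and with morphisms $(\fF_\Theta\otimes\Hom(W,W'))^{\hG}$. The next lemma is the construction of \cite{Laf18,LZ18}.

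\begin{lemma}\label{lem:exc}
Suppose given, for all $I$, a $k$-linear functor $H_I$ from $\Rep(\hG^I)$ to objects with $\Theta^I$-action in a $k$-linear category, with equivariant fusion isomorphisms. Then $H=H_{\{0\}}$ extends naturally to $\cC_\Theta$. The morphism $g_\gamma\otimes\id_W$ acts on $H(V\otimes W)=H_{\{1,0\}}(V\boxtimes W)$ as $(\gamma,1)$.
\end{lemma}

\begin{proof}
A morphism $f$ involves finitely many variables $g_{\gamma_1},\dots,g_{\gamma_n}$. It lies in $D\otimes\Hom(W,W')$ for a finite-dimensional $D\subset k[\hG^n]$ stable under left and right translation. Let $((a_i),b)\in\hG^n\times\hG$ act on $D$ by substituting $b^{-1}g_ia_i$ for $g_i$, and on $W'$ through $b$. Define $H(f)$ as
\[
H(W)\xrightarrow{\ f\ }H(D\otimes W')\xrightarrow{(\gamma_1,\dots,\gamma_n,1)}H(D\otimes W')\longrightarrow H(W'),
\]
where the last map is evaluation at $1\in\hG^n$. By functoriality this does not depend on $D$. It respects composition, by fusion, because multiplication $D\otimes D'\to DD'$ is $\hG^n\times\hG$-equivariant and commutes with evaluation. For $f=g_\gamma\otimes\id_W$ the first map is $\hG\times\hG$-equivariant on $V\boxtimes W$, which gives the last assertion.
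\end{proof}

\subsection{The action of the Weil group}
For $A=\delta$ the following result is due to Xue \cite{Xue20b}. We give a proof that uses only (H1)--(H3).

\begin{proposition}\label{prop:const}
The pullback of $\cH_I(W,A)$ to $\bar\eta^I$ is constant. Its value $H_I(W,A)$ carries a smooth action of $\Gamma^I$, which is functorial and compatible with fusion.
\end{proposition}

\begin{proof}
Write $\cH=\cH_I(W,A)$. Let $\eta^I\subset U^I$ be the set of points that are generic in every factor. We use two lemmas of Drinfeld \cite[\S8]{Laf18}.
\begin{enumerate}[label=(D\arabic*)]
\item A proper closed subset of $U^I$ that is stable under a positive power of each $\Frob_i$ does not meet $\eta^I$.
\item Let $\Gamma_I$ be the group of $\F$-automorphisms of a geometric generic point of $U^I$ that lift products of powers of the $\Frob_i$. It surjects onto $\Gamma^I$, with kernel the Galois group of the function field of $\bar\eta^I$. This kernel lies in every open subgroup of finite index.
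\end{enumerate}

\emph{Step 1.} Let $u=(u_i)\in U^I(\F)$, and choose $e>0$ such that all $\Frob_i^e$ fix $u$. Add legs placed at $u_i$, let $\Z$ act on each of them by the $e$-th power of its partial Frobenius, and apply Lemma \ref{lem:exc}. Doing this for each $i$, we get an action of $\T=\bigotimes_{i\in I}k[\hG]^{\hG}$ on the sheaf $\cH$ that commutes with the $F_i$. We claim that
\begin{equation}\label{eq:ES}
\text{on $\cH_u$, each $F_i^e$ satisfies a monic polynomial over $\T$ with constant term $\pm1$.}
\end{equation}
If $W=\boxtimes W_i$, Lemma \ref{lem:exc} identifies $F_i^e$ with the tautological automorphism of $W_i$, and \eqref{eq:ES} is the Cayley--Hamilton theorem. A general $W$ is filtered by external products, so the claim follows from (H1).

\emph{Step 2.} Let $a$ be a section of $\cH$ on an \'etale open that vanishes generically. Take an irreducible component of its support, and let $Y\subsetneq U^I$ be the closure of its image. Apply \eqref{eq:ES} to the germ of $a$ at a closed point lying on this component only. That germ is a $\T$-linear combination of the germs $F_i^{en}a$ with $n\geq1$. Hence $Y$ lies in a finite union of sets $\Frob_i^{-en}(Y)$ with $n\ge1$, and so equals one of them. By (D1), $Y$ does not meet $\eta^I$. Thus the stalks of $\cH$ over $\eta^I$ inject into the generic stalk $H$.

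\emph{Step 3.} Any element of $H$ lies in the generic stalk of a lisse subsheaf $\cL\subset\cH|_\Omega$ of finite rank, with $\Omega$ dense open. Apply Step 1 at a point $u\in\Omega(\F)$. The translates $F_i^{en}\cL$ are lisse near $u$, so the relations \eqref{eq:ES} among their stalks at $u$ propagate to the generic point. Therefore the generic stalk $M$ of $\sum_{n\in\Z^I}\T F^n\cL$ is a finitely generated $\T$-module. It is stable under $\Gamma_I$. This group acts on $M/\mathfrak aM$ through a finite quotient for every ideal $\mathfrak a$ of finite codimension, because $k=\overline\F_\ell$. By (D2) and Krull's intersection theorem, it acts on $M$ through $\Gamma^I$. So $\Gamma^I$ acts smoothly on $H$, and by Step 2 the sheaf $\cH|_{\bar\eta^I}$ embeds in the constant sheaf $H$.

The image contains $M$ over a dense open $\Omega'$ on which finitely many generating sheaves $F^n\cL$ are lisse. By equivariance it contains $M$ over every partial Frobenius translate of $\Omega'$. These translates cover $\eta^I$ by (D1), so the embedding is an isomorphism. Compatibility with fusion follows from (H2) and (H3).
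\end{proof}

Put $\fF=\fF_\Gamma$, $\cC=\cC_\Gamma$ and $\fE=\fF^{\hG}$. By Lemma \ref{lem:exc}, the functor $W\mapsto H(W,A):=H_{\{0\}}(W,A)$ extends to $\cC$. In particular the \emph{excursion algebra} $\fE$ acts on the cohomological functor $h_P$.

\subsection{Moving a leg to $v$}
The next statement is a version with a fixed leg of the results of \cite{Xue20b,Sal21,EX24}. It is proved by the same duality argument.

\begin{proposition}\label{prop:nearby}
For $W\in\Rep(\hG^\ad)$ there is a $\Gamma^I$-equivariant isomorphism
\[
c_W:H_I(W',Z_WA)\xrightarrow{\ \sim\ }H_{I\sqcup\{0\}}(W'\boxtimes W,A).
\]
It is natural in $W,W',A$, is compatible with fusion in $I$, and carries $m_W$ to the action of $\tau$ on the leg $0$. Moreover $c_W\circ c_V=c_{V\otimes W}$ after fusion of the two new legs.
\end{proposition}

\begin{proof}
Insert a leg moving over $\bar S$, with sheaf $\bar\cS_W$, immediately before the fixed leg. The cohomology is a sheaf $\mathcal F$ on $\bar\eta^I\times\bar S$. By proper base change and Proposition \ref{prop:const}, it is constant on the closed fiber and on the generic fiber, with values the source and target of $c_W$. The base is a limit of smooth connected schemes. Hence the identification on the generic fiber extends uniquely to a map from $\mathcal F$ to a constant sheaf. Let $c_W$ be the restriction of this map to the closed fiber. The legs in $I$ avoid $\bar v$, so fusion and partial Frobenius for them are defined on $\mathcal F$. Inertia acts on $\mathcal F$ as well. Naturality and equivariance now follow from uniqueness.

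With two such legs we get a map to a constant sheaf on $\bar\eta^I\times\bar S\times\bar S$. By uniqueness, its value at $(\bar v,\bar v)$ is $c_W\circ c_V$ if computed along $\bar S\times\bar v$ and $\bar\eta\times\bar S$, and it is $c_{V\otimes W}$ if computed along the diagonal.

To see that $c_W$ is invertible, we may fuse the legs in $I$. Consider
\[
H(W'\otimes W,A)\to H(W'\otimes W,Z_{W^*}Z_WA)\xrightarrow{c_{W^*}}H(W'\otimes W\otimes W^*,Z_WA)\to H(W',Z_WA),
\]
where the outer maps are coevaluation and evaluation. By naturality and multiplicativity, both composites of this map with $c_W$ are induced by $W\to W\otimes W^*\otimes W\to W$, which is the identity.
\end{proof}

\subsection{Relation between the two levels}

\begin{lemma}\label{lem:rotate}
For neutral $A,B\in\cD_\Iw$ there are a neutral $A'\in\cD_\Hs$ and an $\fE$-linear isomorphism $h_\Iw(ACB)\cong h_\Hs(A')$.
\end{lemma}

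\begin{proof}
The object $ACB$ is the convolution over $\Hs$ of the direct image $A_1$ of $A$ on $\Iw\backslash LG^\ad/\Hs$ and the direct image $B_1$ of $B$ on $\Hs\backslash LG^\ad/\Iw$. Consider the stack classifying $\cV$ with an $\Iw$-lattice $\cE_0$ and an $\Hs$-lattice $\cE_1$. By proper base change, $h_\Iw(ACB)$ is its cohomology with coefficients in
\[
\inv(\cE_0,\cE_1)^*A_1\otimes\inv(\cE_1,\varphi\cE_0)^*B_1.
\]
Replace the variable $\cE_0$ by $\cE_2=\varphi\cE_0$. The first factor becomes $\inv(\cE_2,\varphi\cE_1)^*A_2$, where $A_2$ is the Frobenius transport of $A_1$. Forgetting $\cE_2$ gives $h_\Hs(A')$, where $A'$ is the convolution of $B_1$ and $A_2$ over $\Iw$. The same argument works with legs in $U$ and respects (H2) and (H3), so the isomorphism is $\fE$-linear.
\end{proof}

\section{Supports on the dual flag variety}\label{sec:local}

In this section $\cD=\cD_\Iw$, and representations are representations of $\hG^\scn$.

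\subsection{Wakimoto sheaves}
Let $\Lambda$ be the weight lattice of $\hG^\scn$ and $W_0$ the Weyl group. For $w\in\Lambda\rtimes W_0$, let $|w|$ be its length, $\Fl_w$ the Iwahori orbit, and $\Delta_w,\nabla_w$ the standard and costandard perverse sheaves. We normalize the translations so that $|t_\lambda w|=|t_\lambda|+|w|$ for $\lambda$ dominant and $w\in W_0$. Recall that $\nabla_w\nabla_{w'}\cong\nabla_{ww'}$ when lengths add, and that $\nabla_w$ has inverse $\Delta_{w^{-1}}$.

For a simple reflection $s\in W_0$, let $C_s$ be the constant perverse sheaf on $\overline{\Fl}_s\cong\mathbb P^1$. There are triangles
\begin{equation}\label{eq:tri}
C_s\to\nabla_s\to\delta,\qquad\delta\to\Delta_s\to C_s,\qquad C_s[1]\to C_sC_s\to C_s[-1],
\end{equation}
and $C_s\nabla_s\cong\nabla_sC_s\cong C_s[1]$. We use the following results of \cite{Gai01} and \cite[\S3]{AB09}. They are proved for arbitrary coefficient fields in \cite[Chapters 2--5]{AR}.
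\begin{enumerate}[label=(Z\arabic*)]
\item The functor $Z$ is exact and central, and convolution with $Z_W$ is perverse exact. The monodromy $m$ is a unipotent tensor automorphism of $Z$, compatible with the centrality isomorphisms $Z_WA\cong AZ_W$.
\item There is a monoidal functor $\lambda\mapsto J_\lambda$ from $\Lambda$ to $\cD$ with $J_\lambda=\nabla_{t_\lambda}$ for $\lambda$ dominant. For $w\in W_0$, the object $J_\lambda\nabla_w$ is perverse, is supported on $\overline{\Fl}_{t_\lambda w}$, and has rank one on $\Fl_{t_\lambda w}$. One has $\Hom(J_\mu,J_\lambda)=0$ unless $\lambda\le\mu$.
\item The sheaf $Z_W$ has a functorial filtration with graded pieces $W_\mu\otimes J_\mu$, in which lower weights are subobjects. This is compatible with tensor products.
\end{enumerate}
By (Z2) and induction on supports, $\cD$ is generated as a triangulated category by the $J_\lambda\nabla_w$. Hence it is generated by the objects
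\begin{equation}\label{eq:gens}
J_\lambda C\qquad\text{and}\qquad J_\lambda C_{s_1}\cdots C_{s_r}\quad(0\le r<\dim\cB),
\end{equation}
where $\cB$ is the flag variety of $\hG^\scn$ and the $s_i\in W_0$ are simple.

Let $R=\bigoplus_\lambda R_\lambda$, where $R_\lambda=H^0(\cB,\cO(\lambda))$ is the induced module of highest weight $\lambda$. For $\lambda$ dominant, the top quotient in (Z3) is an epimorphism $b_\lambda:Z_{R_\lambda}\to J_\lambda$. If all weights of $W$ are $\le\lambda$, a map $Z_W\to J_\lambda$ is determined by its top graded piece. It follows that the convolution $b_\lambda b_\mu$ is the composite of $b_{\lambda+\mu}$ with the multiplication $R_\lambda\otimes R_\mu\to R_{\lambda+\mu}$.

\subsection{Relations in rank one}
Fix a simple reflection $s$, with simple root $\alpha$ and fundamental weight $\omega$, so that $s\omega=\omega-\alpha$. Let $Z'\subset Z_{R_\omega}$ be the subobject filtered by the $J_\mu$ with $\mu\neq\omega,s\omega$. The quotient $Q_s$ is an extension
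\[
0\to J_{s\omega}\xrightarrow{\ \iota\ }Q_s\xrightarrow{\ b\ }J_\omega\to0 .
\]
The monodromy is trivial on both ends. So $m-1=\iota\circ n\circ b$ on $Q_s$ for a unique $n:J_\omega\to J_{s\omega}$.

\begin{lemma}\label{lem:rank1}\leavevmode
\begin{enumerate}
\item $C_sJ_\omega C_s\cong C_sJ_{s\omega}C_s[2]$.
\item The cone of $n$ lies in the triangulated subcategory generated by $C_sJ_\omega$ and $J_{s\omega}C_s$.
\item For dominant $\lambda$ with $s\lambda=\lambda$ there are isomorphisms $C_sJ_\lambda\cong J_\lambda C_s$. They are multiplicative in $\lambda$, and they are compatible, through $b_\lambda$, with the centrality of $Z_{R_\lambda}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $w=st_\omega$, so that $|w|=|t_\omega|-1$, $sw=t_\omega$ and $ws=t_{s\omega}$. The weight $\omega+s\omega$ is dominant, and $t_{\omega+s\omega}=w^2$ has length $2|w|$. Thus $J_{\omega+s\omega}\cong\nabla_w\nabla_w$, and
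\begin{equation}\label{eq:Jomega}
J_\omega\cong\nabla_s\nabla_w,\qquad J_{s\omega}\cong\nabla_w\Delta_s .
\end{equation}
Therefore $C_sJ_\omega C_s\cong C_s\nabla_wC_s[1]$ and $C_sJ_{s\omega}C_s\cong C_s\nabla_wC_s[-1]$.

(2) Let $n_0$ be the composite $\nabla_s\nabla_w\to\nabla_w\to\nabla_w\Delta_s$. By \eqref{eq:tri} and \eqref{eq:Jomega}, its cone is built from $C_s\nabla_w\cong C_sJ_\omega[-1]$ and $\nabla_wC_s\cong J_{s\omega}C_s[1]$.

Every map $J_\omega\to J_{s\omega}$ is a multiple of $n_0$. Indeed, $\nabla_wC_s$ is the $*$-extension of the constant perverse sheaf on the smooth variety $\Fl_w\cup\Fl_{ws}$. The restriction of $\nabla_{sw}$ to this variety lies in perverse degrees $\le0$ and is supported on a divisor. So $\Hom(J_\omega,\nabla_wC_s)=0$, and every map $J_\omega\to J_{s\omega}$ factors through $\nabla_w$. Finally $\Hom(\nabla_s\nabla_w,\nabla_w)=\Hom(\nabla_s,\delta)=k$.

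It remains to show that $n\neq0$. Let $G_s\subset G^\ad$ be the standard Levi subgroup with Weyl group $\{1,s\}$. Consider hyperbolic localization for a cocharacter with centralizer $G_s$, on the family of affine flag varieties over $\bar S$. It commutes with nearby cycles, equivariantly for inertia \cite[\S3]{Ric19}. On the generic fiber it corresponds, up to shifts, to restriction of representations to the dual of $G_s$ \cite[\S15]{BR18}. The only weights of $R_\omega$ in $\omega+\Z\alpha$ are $\omega$ and $s\omega$. So on the component containing $t_\omega$ we obtain the constant sheaf on a minuscule orbit $\mathbb P^1$. In the Iwahori model of $G_s$ this line degenerates semistably to a union $Y$ of two lines, contained in $\Fl_w\cup\Fl_{sw}\cup\Fl_{ws}$.

Let $\Phi$ be hyperbolic localization followed by restriction to $Y$. Then $\Phi(Z_{R_\omega})$ is a shift of the nearby cycles of a regular semistable curve with one node. By the Picard--Lefschetz formula, $\Phi(m-1)\ne0$ for every $\ell$ (see \cite[\S2]{Sai03}).

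On the other hand $\Phi(Z')=0$, because the support of $Z'$ misses $Y$. To see this, let $\mu$ be a weight of $R_\omega$ with $w\le t_\mu$. Since $|t_\mu|\le|w|+1$ and $w$ is not a translation, $w^{-1}t_\mu$ is an affine reflection. Its linear part is $s$, so $\mu\in\omega+\Z\alpha$, that is, $\mu\in\{\omega,s\omega\}$. If $n$ were zero, $m-1$ would factor through $Z'$, a contradiction.

(3) We have $st_\lambda=t_\lambda s>t_\lambda$. So both $C_sJ_\lambda$ and $J_\lambda C_s$ are the $*$-extension of the constant perverse sheaf on $\Fl_{t_\lambda}\cup\Fl_{st_\lambda}$. Let $W$ have highest weight $\lambda$ with multiplicity one. For every other weight $\mu$ of $W$ we have $t_\lambda\not\le t_\mu$, so the supports of $C_sJ_\mu$ and $J_\mu C_s$ miss this set. By adjunction, the spaces $\Hom(C_sZ_W,C_sJ_\lambda)$ and $\Hom(Z_WC_s,J_\lambda C_s)$ are lines spanned by the maps to the top quotient. Taking $W=R_\lambda$, we can normalize the isomorphism uniquely to be compatible with $b_\lambda$. Taking $W=R_{\lambda'}\otimes R_{\lambda''}$ gives multiplicativity.
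\end{proof}

\subsection{De-equivariantization}
Write $k[\hG^\scn]$ as the union of its finite-dimensional submodules $V$ for left translation. By (Z1), the ind-perverse sheaf $\mathbf A=\varinjlim Z_V$ is a commutative algebra in the center of $\cD$. Let $\cD^\natural$ be the monoidal category of free $\mathbf A$-modules. It has the objects of $\cD$, and
\[
\Hom^\natural(A,B)=\varinjlim\Hom(A,Z_VB).
\]
A cohomological functor $h$ on $\cD$ gives a functor $h^\natural(A)=\varinjlim h(Z_VA)$ on $\cD^\natural$, which is still cohomological on $\cD$. The tensor identity gives isomorphisms $Z_W\cong W\otimes\delta$ in $\cD^\natural$, compatible with tensor products and centrality. This has two consequences.

First, $m_W$ becomes a matrix with entries in the commutative ring $\End^\natural(\delta)$. By (Z1), such an entry acts in the same way at every position in a convolution product.

Second, each $f\in R_\lambda$ gives a morphism $f:\delta\to Z_{R_\lambda}\to J_\lambda$, and convolution of these morphisms is multiplication in $R$. The left and right convolutions of $f$ with $J_\nu$ give the same map $J_\nu\to J_{\lambda+\nu}$. For $\nu$ dominant this holds because they agree after composition with every $g\in R_\nu$, and $b_\nu$ is an epimorphism. The general case follows by invertibility.

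We can now state the local theorem.

\begin{theorem}\label{thm:local}
Let $h$ be a cohomological functor from $\cD$ to graded $k$-vector spaces, and let $V$ be a faithful representation of $\hG^\ad$. Suppose that
\begin{enumerate}[label=(\alph*)]
\item for every $A$, the space $h^\natural(A)$ vanishes in large degrees;
\item for every $A$, the entries of $m_V-1$ act locally nilpotently on $h^\natural(A)$;
\item $h^\natural\ne0$.
\end{enumerate}
Then $h^\natural(ACB)\neq0$ for some $A,B\in\cD$.
\end{theorem}

We fix such an $h$ for the rest of the section. Hypothesis (b) then holds for every representation of $\hG^\scn$. Indeed, $m$ is a unipotent point of $\hG^\scn$ with values in $\End^\natural(\delta)$, and over a field a unipotent element with trivial image in $\hG^\ad$ is trivial.

\subsection{Two-sided supports}
For $A,B\in\cD$ consider the $\Lambda^2$-graded $R\otimes R$-module
\[
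M(A,B)=\bigoplus_{\lambda,\mu\in\Lambda}h^\natural(AJ_\lambda BJ_\mu).
\]
For $x,y\in\cB(k)$, let $M(A,B)_{x,y}$ be its localization at the homogeneous elements of $R\otimes R$ that do not vanish at $(x,y)$. This is a cohomological functor of $B$.

Put $\mathbf J=\bigoplus_\lambda\mathbf AJ_\lambda$. It is a graded $R$-module in the abelian category of ind-perverse $\mathbf A$-modules. The functor $Q\mapsto\bigoplus_\mu h(AQBJ_\mu)$ extends to that category by filtered colimits, and it takes $\mathbf J$ to $M(A,B)$. Its values are modules over the second copy of $R$: an element of $R_\nu$ acts by the map $Q\to QZ_{R_\nu}$ given by the $\mathbf A$-module structure, followed by centrality and $b_\nu$. Short exact sequences of $\mathbf A$-modules give long exact sequences of such modules.

\begin{lemma}\label{lem:koszul}\leavevmode
\begin{enumerate}
\item For $\lambda$ dominant, the Koszul complex of a basis of $R_\lambda$ acting on $\mathbf J$ is exact.
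\item For fixed $A$ and $B$, the degrees of $h^\natural(AJ_\lambda BJ_\mu)$ are bounded above uniformly in dominant $\lambda,\mu$.
\item $M(A,\delta)_{x,y}=0$ if $x\ne y$, and $M(A,\delta)_{y,y}\ne0$ for some $A$ and $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each graded piece is the convolution of $\mathbf A$ with a complex whose terms are $Z_{\wedge^iR_\lambda}J_{\nu-i\lambda}$ and whose differential is induced by $b_\lambda$. This complex has a finite Wakimoto filtration. Its associated graded complex corresponds to the Koszul complex of a nonzero linear form on $R_\lambda$, which is exact.

(2) Let $r$ bound the dimensions of the $R_\omega$ for $\omega$ fundamental. By (1), an upper bound valid for $\lambda-\omega,\dots,\lambda-r\omega$ is valid for $\lambda$, and similarly for $\mu$. So it suffices to bound the finitely many pairs whose coordinates all lie in $(-r,0]$.

(3) Let $\rho$ be the sum of the fundamental weights. The ring $R\otimes R$ acts on $M(A,\delta)$ through multiplication. Hence $f\otimes g-g\otimes f$ acts by zero for $f,g\in R_\rho$, which gives the first assertion. If also all $M(A,\delta)_{y,y}$ vanish, then by the Nullstellensatz $\bigoplus_\lambda h^\natural(AJ_\lambda)$ vanishes after inverting any element of a basis $(f_i)$ of $R_\rho$. By (1), the Koszul complexes of the powers $(f_i^j)$ on $\mathbf J$ are exact. So is their colimit
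\[
0\to\mathbf J\to\bigoplus_i\mathbf J[f_i^{-1}]\to\bigoplus_{i<i'}\mathbf J[(f_if_{i'})^{-1}]\to\cdots .
\]
This finite resolution gives $h^\natural(A)=0$. By (c), that cannot hold for all $A$.
\end{proof}

\subsection{Localization along a line}
A \emph{line of type $s$} is a fiber $L$ of the $\mathbb P^1$-fibration of $\cB$ attached to $s$. Sections of $s$-invariant weight are constant on $L$. Let $M(A,B)_{L,y}$ be the localization of $M(A,B)$ at the homogeneous elements that have $s$-invariant first degree and do not vanish on $L\times\{y\}$. Every $M(A,B)_{x,y}$ with $x\in L$ is a further localization of it.

Let $\sM(A,B)$ be the part of $M(A,B)_{L,y}$ of bidegree $(0,0)$. The part of bidegree $(\lambda,\mu)$ is then $\sM(AJ_\lambda,BJ_\mu)=\sM(A,J_\lambda BJ_\mu)$. By construction $\sM(A,B)$ is a filtered colimit of spaces $h^\natural(AJ_\lambda BJ_\mu)$, with $\lambda,\mu$ dominant and $s\lambda=\lambda$. So it vanishes in large degrees by Lemma \ref{lem:koszul}(2), and Lemma \ref{lem:rank1}(3) gives
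\begin{equation}\label{eq:slide}
\sM(AC_s,B)\cong\sM(A,C_sB).
\end{equation}

\begin{lemma}\label{lem:line}
Let $x\in L$, and let $f\in R_\omega$ vanish at $x$ but not on all of $L$.
\begin{enumerate}
\item If $M(A,B)_{x,y}=0$, then $f\otimes1$ acts bijectively on $M(A,B)_{L,y}$.
\item If $M(A,B)_{x',y}=0$ for all $x'\in L$, then $M(A,B)_{L,y}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $g\in R_\omega$ with $g(x)\ne0$. Localize $R$ at the homogeneous elements of $s$-invariant degree that do not vanish on $L$. The result is the ring of sections of line bundles on $\mathbb P^1$ over a local ring of the partial flag variety. So it is a polynomial ring in $f,g$ over its part of $s$-invariant degree. After a change of basis, the localized Koszul complex of $R_\omega$ is that of $(f,g,0,\dots,0)$. It has the Koszul complex of $(f,g)$ as a direct summand. By Lemma \ref{lem:koszul}(1), the latter is a short exact sequence. With $M=M(A,B)_{L,y}$ we get a long exact sequence
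\[
\cdots\to M\xrightarrow{(g,-f)}M\oplus M\xrightarrow{(f,g)}M\to M[1]\to\cdots .
\]

(1) Modulo $f$, every homogeneous element that is nonzero at $(x,y)$ is a unit times a power of $g$. So the hypothesis says that $g$ is locally nilpotent on the kernel and cokernel of $f$. Exactness at $M\oplus M$ shows that $g$ is injective on the cokernel, so $f$ is surjective. The connecting maps therefore vanish. Hence $g$ is injective on the kernel of $f$, which must be zero.

(2) The annihilator of a homogeneous element of $M$ defines a closed subscheme of $\mathbb P^1$ over a local ring. Its closed fiber is empty, so it is empty. Thus the element is killed by a power of $f$, and it is zero by (1).
\end{proof}

For $y\in\cB(k)$, let $\Sigma_y$ be the set of $x$ such that $M(A,B)_{x,y}\neq0$ for some $A,B$.

\begin{proposition}\label{prop:lines}
A line that meets $\Sigma_y$ is contained in $\Sigma_y$.
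\end{proposition}

\begin{proof}
Suppose that a line $L$ of type $s$ contains a point $x\notin\Sigma_y$. We show that $\sM(A,B)=0$ for all $A,B$, so that $L$ misses $\Sigma_y$.

By Lemma \ref{lem:line}(1), some $f\in R_\omega$ acts bijectively on every $M(A,B)_{L,y}$. The lattice $\Lambda$ is generated by $\omega$ and the $s$-invariant weights. Hence $\sM(A,J_\lambda B)\cong\sM(A,B)$ for all $\lambda$. By \eqref{eq:slide}, the graded space
\[
\sM(A,C_sJ_\lambda C_sB)\cong\sM(AC_s,J_\lambda C_sB)
\]
is independent of $\lambda$. By Lemma \ref{lem:rank1}(1) it is isomorphic to its shift by $2$. It vanishes in large degrees, so it is zero. In particular $\sM(A,C_sC_sB)=0$. The last triangle in \eqref{eq:tri} now makes $\sM(A,C_sB)$ periodic, so
\[
\sM(A,C_sB)=0\qquad\text{for all }A,B.
\]
By Lemma \ref{lem:rank1}(2), the map $n:\sM(A,J_\omega B)\to\sM(A,J_{s\omega}B)$ is therefore bijective.

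Let $\tilde f:\delta\to Z_{R_\omega}\to Q_s$ be the morphism in $\cD^\natural$ given by $f$. As $b\circ\tilde f=f$ acts bijectively, the map $b:\sM(A,Q_sB)\to\sM(A,J_\omega B)$ is surjective in all degrees. So $\iota$ induces an injection. It follows that
\[
(m-1)\circ\tilde f=\iota\circ n\circ f:\ \sM(A,B)\longrightarrow\sM(A,Q_sB)
\]
is injective. But this map kills every element annihilated by the entries of $m_{R_\omega}-1$. These finitely many entries commute and act locally nilpotently. Hence $\sM(A,B)=0$.
\end{proof}

\subsection{Proof of the local theorem}
\begin{proof}[Proof of Theorem \ref{thm:local}]
By Lemma \ref{lem:koszul}(3), some $\Sigma_y$ is nonempty. Any two points of $\cB$ are joined by a chain of lines, so $\Sigma_y=\cB(k)$ by Proposition \ref{prop:lines}.

Let $D(s_1,\dots,s_r)$ be the set of points joined to $y$ by a chain of lines of types $s_1,\dots,s_r$, in this order. We claim that
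\[
M(A,C_{s_1}\cdots C_{s_r})_{x,y}=0\qquad\text{for all $A$ and all }x\notin D(s_1,\dots,s_r).
\]
For $r=0$ this is Lemma \ref{lem:koszul}(3). For $r>0$, the line $L$ of type $s_1$ through $x$ misses $D(s_2,\dots,s_r)$. By induction and Lemma \ref{lem:line}(2), we have $M(A,C_{s_2}\cdots C_{s_r})_{L,y}=0$ for all $A$. The claim follows from \eqref{eq:slide}.

The set $D(s_1,\dots,s_r)$ has dimension at most $r$. Choose $x$ outside all such sets with $r<\dim\cB$. If $h^\natural(ACB)=0$ for all $A$ and $B$, then $M(A,-)_{x,y}$ vanishes on all the generators \eqref{eq:gens}. Thus $x\notin\Sigma_y$, a contradiction.
\end{proof}

\section{Level lowering}\label{sec:lowering}

\subsection{Automorphic forms modulo $\ell$}
For a level $K$, let $\cA(K)$ be the compactly supported cohomology of the groupoid $G(F)\backslash G(\A)/K$ with coefficients in $k$. If $K$ is $\ell$-free, this is the space of finitely supported $k$-valued functions. We have $\cA(K^vP_v)=h_P(\delta)$, where $P_v\subset G(F_v)$ is the parahoric subgroup of type $P$. The algebra $\fE$ acts on $\cA(K)$ by the usual excursion operators.

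From now on $\sigma:\Gal(F^s/F)\to\hG(k)$ is a stable parameter, and $\fm\subset\fE$ is the kernel of evaluation at $(\sigma(\gamma))_\gamma$. A semisimple parameter giving the same ideal is conjugate to $\sigma$ \cite[\S4]{BHKT}. We say that $\sigma$ is \emph{automorphic of level $K$} if $\cA(K)_\fm\ne0$.

\subsection{Localization at a stable parameter}
For neutral $A\in\cD_P$ put
\[
\mathbf M(A)=\varinjlim_{W\subset k[\hG^\ad]}H(W,A)_\fm .
\]
This is the de-equivariantization of a functor on $\cC$, so it is a module over $(k[\hG^\ad]\otimes\fF)^{\hG}=\fF$. Fix a faithful representation $V$ of $\hG^\ad$. By Lemma \ref{lem:exc}, the matrix $g_\gamma\in\End(V)\otimes\fF$ acts on
\begin{equation}\label{eq:matrix}
V\otimes\mathbf M(A)\cong\varinjlim_WH_{\{1,0\}}(V\boxtimes W,A)_\fm
\end{equation}
as $(\gamma,1)$.

\begin{proposition}\label{prop:stable}\leavevmode
\begin{enumerate}
\item For $W\in\Rep(\hG^\ad)$ we have $H(W,A)_\fm\cong h_P(A)_\fm^{\oplus\dim W}$. The map $h_P(A)_\fm\to\mathbf M(A)$ is injective.
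\item For $\gamma\in\Gamma$ and $\phi\in k[\hG]^{\hG}$, the element $\phi(g_\gamma)-\phi(\sigma(\gamma))$ acts locally nilpotently on $\mathbf M(A)$.
\item If $\sigma(\gamma)=1$, the entries of $g_\gamma-1$ on $V$ act locally nilpotently on $\mathbf M(A)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\gamma_1,\dots,\gamma_n\in\Gamma$ whose images generate the finite group $\sigma(\Gamma)$. By the Hilbert--Mumford criterion, a point of $\hG^n$ is stable for $\hG^\ad$ exactly when it lies in no proper parabolic subgroup. The action on the stable locus is proper, so the locus where the stabilizer scheme is trivial is open. There the quotient map is a $\hG^\ad$-torsor \cite[Proposition 0.9]{MFK}. Choose an invariant function $\psi$, nonzero at $(\sigma(\gamma_i))$, whose nonvanishing locus lies in this open set.

(1) By descent, equivariant vector bundles on $\{\psi\ne0\}$ are projective modules over the ring of invariants. So after localizing $\cC$ at $\fm$, each $W\in\Rep(\hG^\ad)$ becomes isomorphic to $k^{\dim W}$, and each inclusion $k\subset W$ splits.

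(2), (3) Let $z\in\mathbf M(A)$, and let $\mathfrak q$ be a prime of $\fF\otimes_\fE\fE_\fm$ containing its annihilator. It suffices to show that the elements in question lie in $\mathfrak q$. Let $\kappa$ be an algebraic closure of the residue field at $\mathfrak q$. Since \eqref{eq:matrix} is a smooth representation of $\Gamma$, the $g_\gamma$ define a homomorphism $\varrho:\Gamma\to\hG^\ad(\kappa)$ with open kernel. Its image is an extension of a cyclic group by a finite group, so it has a central subgroup of finite index. As $\psi\notin\mathfrak q$, the image lies in no proper parabolic subgroup, so its centralizer is finite. Hence $\varrho(\Gamma)$ is finite.

Thus $g_\gamma\in\hG(\kappa)$ has finite order, and $\phi(g_\gamma)$ is congruent modulo $\mathfrak q$ to an element of $k$. This element is $\phi(\sigma(\gamma))$, because $\mathfrak q\cap\fE\subset\fm$. This proves (2). It also shows that the normal subgroup $\varrho(\ker\sigma)$ consists of unipotent elements. If it were nontrivial, its normalizer would lie in a proper parabolic subgroup \cite{BT71}. So it is trivial, which proves (3).
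\end{proof}

\begin{theorem}\label{thm:modl}
Let $\sigma$ be stable and unramified at $v$, and let $K^v$ be any level away from $v$. Suppose that $h_\Iw(A)_\fm\ne0$ for some neutral $A$, as is the case if $\sigma$ is automorphic of level $K^v\Iw_v$. Then $\sigma$ is automorphic of level $K^vG(O_v)$.
\end{theorem}

\begin{proof}
For $A\in\cD_\Iw$ put $h(A)=h_\Iw(A^0)_\fm$, where $A^0$ is the neutral summand of $A$. If $A$ is neutral, Proposition \ref{prop:nearby} identifies $h^\natural(A)$ with $\mathbf M(A)$, and the matrix $m_V$ with $g_\tau$. We have $\sigma(\tau)=1$. So Proposition \ref{prop:stable} gives hypothesis (c) of Theorem \ref{thm:local}, and gives (a) and (b) for neutral $A$. If $A$ is supported on another component, choose $W\neq0$ such that $Z_WA$ is neutral. Then (a) and (b) follow from $h^\natural(Z_WA)\cong W\otimes h^\natural(A)$.

Theorem \ref{thm:local} gives $A$ and $B$ with $h^\natural(ACB)\ne0$. By the same twisting we may take both to be neutral. Then $h_\Iw(ACB)_\fm\ne0$ by Proposition \ref{prop:stable}(1). By Lemma \ref{lem:rotate}, $h_\Hs(A')_\fm\ne0$ for some neutral $A'\in\cD_\Hs$. Passing to a perverse cohomology sheaf, we may take $A'$ to be the Satake sheaf of some $W\in\Rep(\hG^\ad)$. Finally, Propositions \ref{prop:nearby} and \ref{prop:stable}(1) with $P=\Hs$ give
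\[
0\ne h_\Hs(Z_W)_\fm\cong H(W,\delta)_\fm\cong\cA(K^vG(O_v))_\fm^{\oplus\dim W}.\qedhere
\]
\end{proof}

\subsection{Cusp forms in characteristic zero}
Let $K$ be $\ell$-free, and let $O$ be the ring of integers of a large finite extension $E$ of $\mathbb Q_\ell$. Let $\cA_O$ be the module of finitely supported $O$-valued functions on $G(F)\backslash G(\A)/K$. Fix a place $u$ with $K_u=G(O_u)$. Xue \cite[\S\S5,8]{Xue20a} shows that $\cA_O$ is finitely generated over the spherical Hecke algebra $\T_u$, and constructs excursion operators on it. They reduce to ours on $\cA_O\otimes_Ok=\cA(K)$ and restrict to Lafforgue's on cusp forms. The algebra $\mathbf T$ that they generate contains the image of $\T_u$, as the operators $\phi(g_{\Frob_u})$ \cite[\S10]{Laf18}. Thus $\mathbf T$ is finite over $\T_u$ and flat over $O$. By Nakayama's lemma, $\cA(K)_\fm\ne0$ exactly when $\sigma$ defines a maximal ideal of $\mathbf T$, which we again call $\fm$.

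\begin{lemma}\label{lem:lift}
A stable $\sigma$ is automorphic of an $\ell$-free level $K$ if and only if $\sigma\cong\bar\sigma_\pi$ for a cuspidal representation $\pi$ with $\pi^K\ne0$.
\end{lemma}

\begin{proof}
Such a $\pi$ gives a character of $\mathbf T$ that reduces to $\sigma$. Conversely, suppose that $\cA(K)_\fm\ne0$. By Proposition \ref{prop:stable}(1) and (2), this module is killed by a power of a maximal ideal of $\T_u$. So $\mathbf T_\fm/\ell$ is Artinian.

Let $\mathfrak p\subset\fm$ be a minimal prime. The domain $\mathbf T/\mathfrak p$ is flat and of finite type over $O$, and its special fiber has an isolated point. It is therefore an order in a finite extension of $E$. Hence $\mathfrak p$ is an isolated point of $\Spec\mathbf T[1/\ell]$, and $(\cA_O)_{\mathfrak p}$ is a nonzero finite-dimensional direct summand of $\cA_O[1/\ell]$. It is stable under all Hecke operators. Finitely supported Hecke-finite functions are cuspidal \cite[\S8]{Laf18}. An eigenvector of $\mathbf T$ in this summand gives the required $\pi$.
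\end{proof}

\subsection{Proof of the main theorem}\label{ss:main}
For a parahoric subgroup $Q\subset G(F_v)$, let $Q^+$ be its pro-unipotent radical and put $\mathsf Q=Q/Q^+$. The characters of $\mathsf Q$ in Lusztig series labelled by $\ell$-elements form a union of $\ell$-blocks \cite{BM89}. Let $e_Q$ be the corresponding central idempotent.

\begin{definition}\label{def:unip}
An irreducible smooth representation $\pi_v$ is \emph{$\ell$-unipotent} if $e_Q\pi_v^{Q^+}\ne0$ for some $Q$.
\end{definition}

This includes all of Lusztig's unipotent representations, and in particular those with an Iwahori-fixed vector.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\sigma=\bar\sigma_\pi$. By Theorem \ref{thm:modl} and Lemma \ref{lem:lift}, it suffices to find a neutral $A$ with $h_\Iw(A)_\fm\neq0$. If $\pi_v$ has an Iwahori-fixed vector, $A=\delta$ works by Lemma \ref{lem:lift}.

In general choose $Q\supset\Iw_v$ as in Definition \ref{def:unip}. The level $K^vQ^+$ is $\ell$-free, and $\fm$ lies in the support of $e_Q\cA_O$ at this level. So $\Pi=\cA(K^vQ^+)_\fm$ satisfies $e_Q\Pi\ne0$.

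Let $w$ lie in the Weyl group of $Q$. If $\inv(\cE,\varphi\cE)=w$, the $Q$-lattice induced by $\cE$ is fixed by $\varphi$, and $\cE$ is a Borel reduction in relative position $w$ to its Frobenius. So this stratum of $\Sht_I^\Iw$ is the quotient by $\mathsf Q$ of the product of a Deligne--Lusztig variety $X_w$ and the stack of shtukas of level $K^vQ^+$. The resulting spectral sequences are compatible with (H2) and (H3). For $I=\emptyset$ the cohomology of the second factor lies in degree $0$. Up to a shift we get an $\fE$-linear isomorphism, and hence
\[
h_\Iw(\Delta_w)_\fm\cong H^*\bigl(R\Gamma_c(X_w,k)\otimes^L_{k\mathsf Q}\Pi\bigr).
\]
Let $Y_w\to X_w$ be the quotient of the Deligne--Lusztig torsor by the prime-to-$\ell$ part of its structure group. By Bonnaf\'e and Rouquier \cite[Th\'eor\`eme A]{BR03}, the complexes $R\Gamma_c(Y_w,k)$ generate the category of perfect complexes over $e_Qk\mathsf Q$. So $R\Gamma_c(Y_w,k)\otimes^L_{k\mathsf Q}\Pi\ne0$ for some $w$. The complex for $X_w$ is obtained from this bounded complex by taking derived coinvariants under an $\ell$-group. These are nonzero in the top degree, so $A=\Delta_w$ works.
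\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
Let $v\in\Sigma$. A conjugate of $\sigma_\pi$ has integral values. Its reduction is conjugate to $\bar\sigma_\pi$, since the latter lies in no proper parabolic subgroup. So $\sigma_\pi$ maps inertia at $v$ to a pro-$\ell$ group. By \cite{GL17}, the parameter of $\pi_v$ is the semisimplified restriction of $\sigma_\pi$. Hence $\pi_v$ is $\ell$-unipotent by (LI). Apply Theorem \ref{thm:main} at $v$, and repeat at the other places of $\Sigma$. All the levels that occur are contained in $K'$, so they are $\ell$-free.
\end{proof}

\end{document}
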